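# Projective Clustering in Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Projective clustering asks for $k$ flats of dimension $j$ that minimize the $\ell_q$ norm of the distances from $n$ given points in $\mathbb R^d$ to their nearest flat. We give a randomized $(1+\varepsilon)$-approximation that runs in time $f(k,j,q,\varepsilon)\,nd$, for every $q\in[1,\infty]$ and arbitrary real input. It was open whether any approximation ratio depending only on $k$ and $d$ can be achieved in time $g(k,d)\,n^{O(1)}$. We also prove a dimension-free approximate Helly theorem for covering by $k$ flats. The main tool is the rescaling lemma of Brown, Laddha and Singh, applied to differences between candidate solutions.

## 1. Introduction

Let $P$ be a multiset of $n$ points in $\mathbb R^d$. For a tuple $X=(F_1,\dots,F_k)$ of $j$-dimensional affine subspaces ($j$-flats), put
$$\operatorname{dist}(p,X)=\min_i\operatorname{dist}(p,F_i),\qquad \operatorname{cost}(P,X)=\big\|(\operatorname{dist}(p,X))_{p\in P}\big\|_q .$$
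Projective clustering asks for an $X$ of minimum cost, which we denote by $\mathrm{OPT}$. The case $q=2$ is least-squares subspace clustering. The case $q=\infty$ is covering by $k$ slabs or cylinders of minimum width.

### Previous results

* **One flat.** For $k=1$, linear-time approximation schemes are due to Har-Peled and Varadarajan [14] and to Shyamalkumar and Varadarajan [20].
* **General $k$ and $j$.** The known approximation schemes take time $d\,n^{\mathrm{poly}(k,j,1/\varepsilon)}$. See Har-Peled and Varadarajan [13] for $q=\infty$, and Deshpande, Rademacher, Vempala and Wang [7] for $q=2$. For $q=2$ there is also an exact algorithm with running time $n^{O(dk(j+1))}$ [3].
* **Special cases.** Near-linear schemes are known for $j=0$ [15] and $j=1$ [1, 22]. Har-Peled [12] gave one for two slabs in $\mathbb R^3$, as a first step towards $k$ slabs. He also showed that small coresets do not exist even in that case.
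* **Bounded integer input.** For integer coordinates of magnitude at most $U$, there are coresets of size polynomial in $\log U$ and $\log n$ [9, 11, 21, 22]. The degree of the polynomial grows with $k$. This gives near-linear time when $U=n^{O(1)}$, but not in general.
* **Relaxed guarantees.** Other linear-time algorithms use $O(k\log n)$ flats [10], or discard points or assume regularity of the input [8].

Bentert, Fomin, Golovach, Saha, Seetharaman, Simonov and Upasana [3, Section 6] state the following open problem for $q=2$. Is there an algorithm with approximation ratio $f(d,k)$ and running time $g(d,k)\,n^{O(1)}$, for any computable functions $f$ and $g$?

### New results

As in [3], we work in the real RAM model. We allow random choices, square roots, and $q$-th powers and roots.

**Theorem 1.** Let $k\ge1$, $j\ge0$, $q\in[1,\infty]$ and $\varepsilon\in(0,1]$. There is a randomized algorithm that, given any $n$ points in $\mathbb R^d$, runs in time $f(k,j,q,\varepsilon)\,nd$ and with probability at least $2/3$ returns $k$ $j$-flats of cost at most $(1+\varepsilon)\mathrm{OPT}$. The function $f$ is computable. The same holds for linear subspaces in place of flats.

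This answers the question of [3] with ratio $1+\varepsilon$, in linear time, and without treating $d$ as a parameter. It also gives a linear-time scheme for covering by $k$ slabs in any fixed dimension. Our $f$ comes from Ramsey's theorem and is of tower type, so the algorithm is not practical.

Known hardness results explain the parameters. Deciding whether $\mathrm{OPT}=0$ is NP-hard for $d=2$ with $k$ unbounded [18], and for $k=2$ with $j$ unbounded [3]. Exact optimization for $q=2$ is W[1]-hard in $k$ even in the plane [3].

Although small coresets do not exist, a bounded number of points always certifies the optimal covering radius up to a factor $1+\varepsilon$.

**Theorem 2.** For all $k,j,\varepsilon$ there is a number $c^*$, independent of $d$, with the following property. Let $P\subset\mathbb R^d$ be finite. If every set of at most $c^*$ points of $P$ lies within distance $1$ of a union of $k$ $j$-flats, then $P$ lies within distance $1+\varepsilon$ of such a union.

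Both theorems follow from a statement about sequences of subspaces.

**Theorem 3 (consensus).** For all $j\ge1$ and $\eta>0$ there is an $m$ such that for every $R\ge m$ there is an $N$ with the following property. Let $F_1,\dots,F_N\subseteq\mathbb R^d$ be linear subspaces of dimension at most $j$. Then there are $J\subseteq[N]$ with $|J|=R$ and a linear subspace $F^*$ of dimension at most $j$ such that, for every $p\in\mathbb R^d$,
$$\operatorname{dist}(p,F^*)\le(1+\eta)\cdot\big(\text{the $m$-th smallest of the numbers }\operatorname{dist}(p,F_t),\ t\in J\big).$$
The numbers $m$ and $N$ are computable and independent of $d$.

It is essential that $m$ does not depend on $R$. A point close to even a small fraction of the selected subspaces is then close to $F^*$.

### Method and credit

Brown, Laddha and Singh [4], building on Madan et al. [17], showed that every family of vectors has a small *core*, found by maximizing a determinant. After rescaling by the core, all other vectors are short. They guess the core of an optimal solution and then round a convex relaxation.

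Guessing a core for each cluster would put $k$ and $j$ in the exponent of $n$. We instead apply their lemma to the differences in a bounded sequence of candidate solutions. Since the core is small, the sequence can be cut at a place that avoids it. We show that one subspace can then stand in for both sides of the cut. Ramsey's theorem turns this into Theorem 3. The algorithm computes a bounded number of candidates from small samples, so that each point is neglected by only a few of them, and combines them using Theorem 3.

Several supporting ideas have precedents. Lemma 9 follows the core-set arguments of [13, 14]. The random projection in Lemma 12 follows Arriaga and Vempala [2]. Resampling neglected points is in the spirit of Clarkson [6]. Our use of Ramsey's theorem is in the spirit of work on unavoidable Tverberg partitions [5, 19].

## 2. Conventions and standard tools

A *$j$-space* is a linear subspace of dimension at most $j$. We write $\Pi_F$ for the orthogonal projection onto $F$ and $A^+$ for the pseudoinverse of $A$. For sets of integers, $A<B$ means that every element of $A$ is smaller than every element of $B$. The accuracy parameter $\eta$ lies in $(0,1/2]$. Constants, including those in $O(\cdot)$, may depend on $k,j,q,\eta$, but never on $n$ or $d$.

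We first reduce flats to linear subspaces.

**Lemma 4.** Suppose $\Lambda>0$ and $|p|\le\Lambda$ for all $p\in P$. Put $\hat p=(p,2\Lambda/\eta)\in\mathbb R^{d+1}$.

(a) For every $j$-flat $F$ there is a $(j+1)$-space $G$ with $\operatorname{dist}(\hat p,G)\le\operatorname{dist}(p,F)$ for all $p\in P$.

(b) From any $(j+1)$-space $G$ one can compute a $j$-flat $F$ with $\operatorname{dist}(p,F)\le(1+\eta)\operatorname{dist}(\hat p,G)$ for all $p\in P$.

*Proof.* For (a), take the span of $F\times\{2\Lambda/\eta\}$.

For (b), let $e$ be the last unit vector. If $\operatorname{dist}(e,G)>\eta$, then $\operatorname{dist}(\hat p,G)\ge2\Lambda-|p|\ge|p|$, and any flat through the origin works. Otherwise let $F$ be a $j$-flat containing $\{x:(x,2\Lambda/\eta)\in G\}$. The vector $z=\hat p-\Pi_G\hat p$ satisfies $|\langle z,e\rangle|\le\eta|z|$. The point
$$\Pi_G\hat p+\langle z,e\rangle\,\Pi_Ge/|\Pi_Ge|^2$$
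lies in $G$ and has the same last coordinate as $\hat p$. Its squared distance from $\hat p$ is at most $|z|^2/(1-\eta^2)\le(1+\eta)^2|z|^2$. ∎

From now on, a *solution* is a $k$-tuple of $j$-spaces, and $1\le j<d$. Besides Ramsey's theorem, the minimax theorem and standard facts on hyperplane arrangements, we use three published results.

**(T1) One subspace [14, 20].** Given $n$ points, one can compute in time $O(nd)$ a $j$-space whose cost is within a factor $1+\eta$ of the best $j$-space, with probability at least $1/2$. Repetition raises this probability to any constant below $1$.

For $q=\infty$ the algorithm of [14] returns a flat. We apply it to $P\cup-P$ and translate the result to the origin. By symmetry and convexity, this does not increase the cost.

**(T2) Random projection (see [23]).** For $0<\beta\le1/2$ there is a random linear map $\Gamma:\mathbb R^d\to\mathbb R^D$, with $D=O(\log(1/\beta))$, with the following property. On any fixed $(j+1)$-space, $|z|\le|\Gamma z|\le(1+\eta)|z|$ holds for all $z$ with probability at least $1-\beta/k$. Hence, for a fixed point $p$ and solution $X$, with probability at least $1-\beta$,
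$$\operatorname{dist}(p,X)\le\operatorname{dist}(\Gamma p,\Gamma X)\le(1+\eta)\operatorname{dist}(p,X).\tag{1}$$

**(T3) Uniform convergence (see [16]).** Consider a set system of VC dimension $v$. With probability at least $1-\beta$, an i.i.d. sample of size $O((v+\log(1/\beta))/\delta^2)$ estimates the measures of all its sets within $\delta$.

## 3. Cutting a sequence of subspaces

The following is the rescaling lemma of [4] in the form we need. The proof is theirs, with a smaller core.

**Lemma 5 (core).** Let $(\Delta_t)$ be a finite family of linear maps from $\mathbb R^j$ to a Euclidean space. There is a set $S$ of at most $2j$ indices such that $A=\sum_{s\in S}\Delta_s^\top\Delta_s$ satisfies, for all $t$,
$$\ker A\subseteq\ker\Delta_t,\qquad \|\Delta_t\|_A^2:=\operatorname{tr}(A^+\Delta_t^\top\Delta_t)\le j .$$

*Proof.* Write each $\Delta_t^\top\Delta_t$ as a sum of $j$ matrices $vv^\top$. Work in the span of all these vectors, which has dimension $e\le j$. If there are at most $2j$ vectors, let $C$ contain them all. Otherwise let $C$ be a subfamily of $2j$ vectors maximizing $\det\sum_{u\in C}uu^\top$.

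Put $A_0=\sum_{u\in C}uu^\top$ and $\ell(v)=v^\top A_0^{-1}v$. Then $\ell(u)\le1$ for $u\in C$. Exchanging $u\in C$ for $v\notin C$ does not increase the determinant, so
$$(1-\ell(u))(1+\ell(v))+(u^\top A_0^{-1}v)^2\le1 .$$
Sum over $u\in C$, using $\sum_u\ell(u)=e$ and $\sum_u(u^\top A_0^{-1}v)^2=\ell(v)$. This gives $\ell(v)\le e/(2j-e+1)\le1$.

Let $S$ consist of the indices that contribute a vector to $C$. Then $A\succeq A_0$, and both claims follow. ∎

On maps that vanish on $\ker A$, the norm $\|\cdot\|_A$ is Euclidean, and
$$|\Delta x|^2\le\|\Delta\|_A^2\;x^\top Ax .\tag{2}$$

**Lemma 6.** There is $L_0=L_0(j,\eta)$ with the following property. For any linear maps $W_1,\dots,W_{L_0}$ from $\mathbb R^j$ to a Euclidean space $H$, there are an index $1\le v<L_0$ and a linear map $W$ such that, for all $x\in\mathbb R^j$ and $y\in H$,
$$|y-Wx|\le(1+\eta)\min\Big\{\max_{t\le v}|y-W_tx|,\ \max_{t>v}|y-W_tx|\Big\}.$$

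*Proof.* Put $h=\lceil384j^4/\eta^2\rceil$ and $L_0=(2j+1)2^h$. Apply Lemma 5 to the maps $W_t-W_1$, obtaining a set $S_1$ and a matrix $A$. Apply it again to the maps $W_{t+1}-W_t$, obtaining a set $S_2$.

*Choosing the cut.* Some interval of $2^h$ indices avoids $S_2$. Subdivide it dyadically. For a dyadic interval $I$, let $\overline W_I$ be the average of $W_t$ over $t\in I$.

At each level, the mean of $\|\overline W_I-W_1\|_A^2$ lies in $[0,j]$. By the parallelogram law, passing to the next level increases this mean by the mean of $\frac14\|\overline W_I-\overline W_{I'}\|_A^2$ over sibling pairs $I<I'$. There are $h$ such steps, so some siblings satisfy
$$\|\Delta\|_A^2\le4j/h,\qquad\text{where }\Delta=\overline W_I-\overline W_{I'}.\tag{3}$$
Let $v=\max I$. Then $v\notin S_2$.

*Bounding $\Delta$.* Call a pair of indices *one-sided* if both are at most $v$ or both exceed $v$. By (2),
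$$|(W_{v+1}-W_v)x|^2\le j\sum_{t\in S_2}|(W_{t+1}-W_t)x|^2 .$$
All pairs on the right are one-sided, because $v\notin S_2$.

Now consider $x^\top Ax=\sum_{s\in S_1}|(W_s-W_1)x|^2$. The terms with $s\le v$ are one-sided. For $s>v$ we have
$$|(W_s-W_1)x|^2\le3\big(|(W_s-W_{v+1})x|^2+|(W_{v+1}-W_v)x|^2+|(W_v-W_1)x|^2\big).$$
Thus $x^\top Ax$ is at most a fixed nonnegative combination of one-sided terms $|(W_s-W_t)x|^2$, of total weight at most $2j(6+6j^2)\le24j^3$. By (2) and (3),
$$|\Delta x|^2\le x^\top B_-x+x^\top B_+x .\tag{4}$$
Here $B_-\succeq0$ collects the pairs to the left of the cut, and $B_+\succeq0$ collects those to the right. Each has total weight at most $96j^4/h\le\eta^2/4$.

*Splitting $\Delta$.* Put $B=B_-+B_+$ and $\Delta_\pm=\Delta B^+B_\pm$. By (4), $\Delta$ vanishes on $\ker B$, so $\Delta=\Delta_-+\Delta_+$. Using (4) and $0\preceq B_\pm\preceq B$,
$$|\Delta_\pm x|^2\le x^\top B_\pm B^+B_\pm x\le x^\top B_\pm x .$$
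Define
$$W=\overline W_I-\Delta_-=\overline W_{I'}+\Delta_+ .$$
Suppose $|y-W_tx|\le\rho$ for all $t\le v$. Then $|y-\overline W_Ix|\le\rho$ and $x^\top B_-x\le(\eta^2/4)(2\rho)^2$. Hence $|y-Wx|\le(1+\eta)\rho$. The second expression for $W$ gives the same bound for the indices $t>v$. ∎

Call a $j$-space $F$ a *$\lambda$-proxy* for a finite nonempty family $\mathcal A$ of $j$-spaces if
$$\operatorname{dist}(p,F)\le\lambda\max_{G\in\mathcal A}\operatorname{dist}(p,G)\quad\text{for all }p\in\mathbb R^d .$$
A proxy for a family is also a proxy for any larger family. When a sequence $(F_t)$ is given, we identify sets of indices with the corresponding families.

**Lemma 7 (cut).** For every $\lambda>1$ there is $L=L(j,\lambda)$ with the following property. For any $j$-spaces $F_1,\dots,F_L$ there is an index $1\le v<L$ such that $\{1,\dots,v\}$ and $\{v+1,\dots,L\}$ have a common $\lambda$-proxy.

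*Proof.* Choose $\eta$ with $(1+\eta)^2\le\lambda$ and an integer $b$ with $1-3j/b\ge(1+\eta)^{-2}$. Put $M=bL_0$. Enlarging $F_t$ only decreases distances, so we may assume it has an orthonormal basis $u_{t,1},\dots,u_{t,j}$.

Colour each pair $\{s,t\}$ by the integers $\lfloor M\langle u_{s,i},u_{t,i}\rangle\rfloor$, $i\in[j]$. For large $L$, Ramsey's theorem gives a monochromatic set $K$ of size $M$.

For each $i$, the Gram matrix of $(u_{t,i})_{t\in K}$ has the form $\kappa\mathbf 1\mathbf 1^\top+(1-\kappa)I+E$. Here $|\kappa|\le1$, and the entries of $E$ lie in $[0,1/M]$, so $\|E\|\le1$. The second largest eigenvalue of the Gram matrix is therefore at most $3$. The matrix $\sum_{t\in K}u_{t,i}u_{t,i}^\top$ has the same nonzero eigenvalues. Let $V$ be a $j$-dimensional subspace containing a top eigenvector of each of these $j$ matrices. Then
$$\sum_{t\in K}|\Pi_{F_t}y|^2\le3j|y|^2\quad\text{for all }y\in V^\perp .$$

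Split $K$ into $L_0$ consecutive blocks of size $b$. For a block $C$, consider the positive semidefinite quadratic form
$$\varphi_C(p)=\frac1b\sum_{t\in C}\operatorname{dist}(p,F_t)^2 .$$
For $y\in V^\perp$ we have $\varphi_C(y)\ge(1+\eta)^{-2}|y|^2$. For $x\in V$, let $W_Cx$ be the vector $y\in V^\perp$ that minimizes $\varphi_C(x+y)$. The map $W_C$ is linear. Completing the square gives
$$\varphi_C(x+y)=\varphi_C(x+W_Cx)+\varphi_C(y-W_Cx).$$
It follows that
$$|y-W_Cx|\le(1+\eta)\max_{t\in C}\operatorname{dist}(x+y,F_t).$$

Apply Lemma 6 to the maps $W_C:V\to V^\perp$, obtaining a cut between two blocks and a map $W$. The graph $F=\{x+Wx:x\in V\}$ satisfies $\operatorname{dist}(x+y,F)\le|y-Wx|$. So $F$ is a $(1+\eta)^2$-proxy for both sides of the cut. ∎

## 4. Proof of the consensus theorem

We first pass from two blocks to any fixed number of blocks.

**Lemma 8.** Let $\lambda>1$, $c\ge1$ and $b=L(j,\lambda)^{c-1}$. For every $R$, every sufficiently long sequence of $j$-spaces has an index set $J$ of size $R$ with the following property:

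$(\mathrm P_c)$ Any subsets $A_1<\dots<A_c$ of $J$, each of size $b$, have a common $\lambda^{c-1}$-proxy.

The required length is computable from $j,\lambda,c,R$.

*Proof.* We use induction on $c$. For $c=1$, each subspace is its own proxy.

For the step from $c$ to $c+1$, put $b'=Lb$ and pass to a long subsequence that satisfies $(\mathrm P_c)$. Call a set of $(c+1)b'$ indices *good* if its $c+1$ consecutive blocks of size $b'$ have a common $\lambda^c$-proxy.

We claim that every set of $(c+2)b'$ indices contains a good set. Split it into blocks $K_1<\dots<K_{c+2}$ of size $b'$. Split $K_{c+1}$ further into blocks $C_1<\dots<C_L$ of size $b$. By $(\mathrm P_c)$, for each $t\in[L]$ the sets $K_1,\dots,K_{c-1},C_t$ have a common $\lambda^{c-1}$-proxy $G_t$.

Apply Lemma 7 to $G_1,\dots,G_L$. We obtain an index $v$ and a $j$-space that is a $\lambda^c$-proxy for each of
$$K_1,\ \dots,\ K_{c-1},\qquad C_1\cup\dots\cup C_v,\qquad C_{v+1}\cup\dots\cup C_L .$$
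Pad the last two sets to size $b'$ with elements of $K_c$ and $K_{c+2}$, respectively. The union of the resulting $c+1$ sets is good, which proves the claim.

By Ramsey's theorem, there is an index set of size $\max\{R,(c+2)b'\}$ whose $(c+1)b'$-subsets are either all good or all not good. The claim excludes the second alternative. ∎

The next lemma shows that a bounded number of points is enough to test closeness to a single subspace.

**Lemma 9.** There are $c=c(j,\eta)$ and $g=g(j,\eta)$ with the following property. Let $T\subset\mathbb R^d$ be finite and let $\rho:T\to[0,\infty)$. Suppose that every set of at most $c$ points of $T$ admits a $j$-space $F$ with $\operatorname{dist}(p,F)\le\rho(p)$ on that set. Then there is a $j$-space $G$, contained in the span of at most $g$ points of $T$, such that
$$\operatorname{dist}(p,G)\le(1+\eta)\rho(p)\quad\text{for all }p\in T .$$

*Proof.* It suffices to treat $\rho>0$. The general case follows by using $\rho+\tau$ and letting $\tau\to0$, since $T$ has finitely many subsets and the set of $j$-spaces is compact. Replacing $p$ by $p/\rho(p)$, we assume $\rho\equiv1$. We also assume $\dim\operatorname{span}T>j$, since otherwise $G=\operatorname{span}T$ works.

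*A core.* Choose $a_1,\dots,a_j\in T$ spanning a parallelepiped of maximum $j$-volume. Every $p\in T$ can be written as
$$p=\sum_i\alpha_ia_i+w,\qquad w\perp a_1,\dots,a_j,\qquad|\alpha_i|\le1,\qquad|w|\le j+1 .\tag{5}$$
The bound on $\alpha_i$ holds because replacing $a_i$ by $p$ multiplies the volume by at least $|\alpha_i|$.

To bound $w$, take a $j$-space within distance $1$ of $a_1,\dots,a_j,p$; we will have $c\ge j+1$. The projections of these points onto it are linearly dependent. Normalize the largest coefficient of a dependence to $1$. This shows that one of the points lies within distance $j+1$ of the span of the others. So their $(j+1)$-volume is at most $j+1$ times the maximum $j$-volume. It also equals $|w|$ times that maximum, which proves (5).

*Nets.* Put $h=\lceil40j^3/\eta^2\rceil$ and $g=j+h$. Let $V$ be a subspace of dimension at most $g$ that contains all the $a_i$. Let $\mathcal G(V)$ be the set of $j$-spaces $G\subseteq V$ that lie within distance $1$ of every $a_i$. By (5), for $p\in T$ and $G,G'\in\mathcal G(V)$,
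$$|\operatorname{dist}(p,G)-\operatorname{dist}(p,G')|\le\sum_i|(\Pi_G-\Pi_{G'})a_i|+(j+1)\|\Pi_G-\Pi_{G'}\| .$$
The vectors $a_i-\Pi_Ga_i$ lie in the unit ball of $V$, and $\Pi_G$ lies in the unit ball of operators on $V$. Hence there is a net $\mathcal N(V)\subseteq\mathcal G(V)$, of size at most some $\nu=\nu(j,\eta)$, that approximates the distance function of every $G\in\mathcal G(V)$ within $\eta/2$ on $T$.

*A tree of witnesses.* Suppose the conclusion fails. Build a tree of depth $h$ whose nodes are subspaces, with root $\operatorname{span}(a_1,\dots,a_j)$. At an internal node $V$, for each $G'\in\mathcal N(V)$, choose a witness $p\in T$ with $\operatorname{dist}(p,G')>1+\eta$ and create the child $V+\mathbb Rp$.

Put $c=j+\nu+\dots+\nu^h$. By hypothesis, some $j$-space $F$ lies within distance $1$ of all the $a_i$ and all witnesses. Define $e_i=a_i-\Pi_Fa_i$ and
$$\Phi(V)=\sum_i|\Pi_Ve_i|^2+\|\Pi_V\Pi_F\|_{\mathrm{Frob}}^2\in[0,2j].$$

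At an internal node $V$, the $j$-space $G=\Pi_VF$ belongs to $\mathcal G(V)$. The witness $p$ of a net element approximating $G$ satisfies $\operatorname{dist}(p,G)>1+\eta/2$. Let $V'=V+\mathbb Rp$ and $\Pi=\Pi_{V'}-\Pi_V$. Then
$$1+\eta/2<|p-\Pi_V\Pi_Fp|\le|\Pi_{V'}(p-\Pi_Fp)|+|\Pi\,\Pi_Fp|\le1+|\Pi\,\Pi_Fp| .$$
Since $\Pi a_i=0$, (5) gives $\Pi\,\Pi_Fp=-\sum_i\alpha_i\Pi e_i+\Pi\,\Pi_Fw$. By Cauchy–Schwarz,
$$\eta^2/4<\big(j+(j+1)^2\big)\big(\Phi(V')-\Phi(V)\big)\le5j^2\big(\Phi(V')-\Phi(V)\big).$$
Following such children for $h$ steps increases $\Phi$ by more than $2j$, a contradiction. ∎

**Proof of Theorem 3.** It suffices to prove the bound with factor $(1+\eta)^2$. Take $c$ from Lemma 9, choose $\lambda>1$ with $\lambda^{c-1}\le1+\eta$, and take $b$ from Lemma 8. Put $m=cb$, which does not depend on $R$. Let $J$ be given by Lemma 8. Let $\rho(p)$ be the $m$-th smallest of the numbers $\operatorname{dist}(p,F_t)$, $t\in J$.

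Consider any points $p_1,\dots,p_c$. For each $u$, let $J_u\subseteq J$ consist of $m$ indices $t$ with $\operatorname{dist}(p_u,F_t)\le\rho(p_u)$. Scan $J$ from left to right until some $J_u$ has contributed $b$ indices. Call these indices $A_u$, retire this $u$, reset the counts, and continue the scan. Each stage uses at most $b$ indices of each unretired set, so all $c$ stages can be completed.

The sets $A_u\subseteq J_u$ lie in disjoint intervals. By $(\mathrm P_c)$, there is a $j$-space $F$ with $\operatorname{dist}(p_u,F)\le(1+\eta)\rho(p_u)$ for all $u$.

By Lemma 9, every finite $T\subset\mathbb R^d$ therefore admits a $j$-space $F^*$ with $\operatorname{dist}(p,F^*)\le(1+\eta)^2\rho(p)$ on $T$. By compactness of the set of $j$-spaces, one $F^*$ works for all of $\mathbb R^d$. ∎

From now on, $m$ is the constant of Theorem 3. Given solutions $X_t=(F_{t,1},\dots,F_{t,k})$ and an index set $J$ with $|J|\ge m$, define
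$$\rho_{J,i}(p)=\text{the $m$-th smallest of }\operatorname{dist}(p,F_{t,i}),\ t\in J,\qquad\rho_J(p)=\min_i\rho_{J,i}(p).$$
It follows from the definition that
$$\#\{t\in J:\operatorname{dist}(p,X_t)<\rho_J(p)\}<km .\tag{6}$$

**Corollary 10.** For every $R\ge m$ there is an $N$ with the following property. For any solutions $X_1,\dots,X_N$, there are $J\subseteq[N]$ with $|J|=R$ and a solution $(F_1^*,\dots,F_k^*)$ such that $\operatorname{dist}(p,F_i^*)\le(1+\eta)\rho_{J,i}(p)$ for all $p$ and $i$.

*Proof.* Apply Theorem 3 to the $k$ coordinates in turn, each time inside the index set found previously. Shrinking an index set can only increase an $m$-th smallest value, so the earlier inequalities remain true. ∎

## 5. The algorithm

We begin with a slow approximation scheme, which will be run only on samples. Such schemes are known [7, 13]. We include a proof that covers every $q$.

**Lemma 11.** There are an integer constant $\gamma\ge1$ and an algorithm that, given $s$ points, runs in time $O(ds^\gamma)$ and with probability at least $1/2$ returns a solution within a factor $(1+\eta)^2$ of optimal.

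*Proof.* Let $(F_1,\dots,F_k)$ be optimal. Apply Lemma 9 with $\rho=\operatorname{dist}(\cdot,F_i)$ for each $i$. This gives a $(1+\eta)$-approximate solution $(G_1,\dots,G_k)$ inside the span $V$ of at most $kg$ input points. Enumerate all such spans.

Writing $p_V=\Pi_Vp$, we have
$$\operatorname{dist}(p,G_i)^2-\operatorname{dist}(p,G_{i'})^2=\langle\Pi_{G_{i'}}-\Pi_{G_i},\,p_Vp_V^\top\rangle .$$
For a fixed pair $i,i'$, the signs of these numbers describe a face of an arrangement of at most $s$ hyperplanes in dimension at most $(kg)^2$. The arrangement depends only on $V$, and its faces can be listed in time $s^{O(1)}$.

Trying every choice of one face per pair gives a list of $s^{O(1)}$ partitions of the input. This list includes a partition by nearest $G_i$. Apply (T1), with failure probability at most $1/(2k)$, to each part of each partition. Return the cheapest solution found. ∎

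**Lemma 12.** For every constant $\beta\in(0,1)$ there is a constant $C\ge1$ with the following property. Let $\delta\in(0,1)$, and let $\mu$ be a finitely supported distribution on $\mathbb R^d$. Let $\hat\mu$ be the empirical distribution of at least $C\delta^{-3}$ independent samples. With probability at least $1-\beta$, for all solutions $X$ and all $\tau\ge0$,
$$\mu\{p:\operatorname{dist}(p,X)>(1+\eta)\tau\}\le\hat\mu\{p:\operatorname{dist}(p,X)>\tau\}+\delta .$$

*Proof.* Take $\Gamma$ from (T2), with failure probability $\delta/16$, independently of the sample. Then $D=O(\log(2/\delta))$.

Fix a sample for which the conclusion fails, and fix a violating pair $(X,\tau)$. By Markov's inequality, with probability at least $1/2$ over $\Gamma$, the points that violate (1) have mass at most $\delta/4$ under both $\mu$ and $\hat\mu$. In that event the set
$$E=\{p:\operatorname{dist}(\Gamma p,\Gamma X)>(1+\eta)\tau\}$$
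satisfies $\mu(E)-\hat\mu(E)>\delta/2$.

Now fix $\Gamma$ instead. Each set of this form is an intersection of $k$ halfspaces in the $D^2$ entries of $(\Gamma p)(\Gamma p)^\top$. These sets have VC dimension $O(D^2)$. By (T3), for large $C$, the probability that any of them has error above $\delta/2$ is at most $\beta/2$.

Comparing the two estimates shows that the conclusion fails with probability at most $\beta$. ∎

The next lemma produces a candidate that is good outside a small, evenly spread set of points.

**Lemma 13.** Let $r$ be a constant. Given $\delta\in(0,1)$ and a partition of $P$ into at most $r$ classes, one can compute in time $O(nd+d\delta^{-3\gamma})$ a solution $X$ and a set $Z\subseteq P$ such that:

1. $|Z\cap Y|\le\delta|Y|$ for every class $Y$;
2. with probability at least $\eta/8$, $\operatorname{cost}(P\setminus Z,X)\le(1+\eta)^4\mathrm{OPT}$.

*Proof.* Take $C$ from Lemma 12 with $\beta=\eta/(4r)$, and put $s=\lceil C(2/\delta)^3\rceil$. Call a class *large* if it has more than $s$ points. Form a multiset $Q$ as follows. Include all points of the classes that are not large. From each large class $Y$, draw $s$ independent uniform samples and include them after multiplying by $(|Y|/s)^{1/q}$. For $q=\infty$ this factor is $1$.

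Compute $X$ by applying Lemma 11 to $Q$. Let $Z$ consist of the $\lfloor\delta|Y|\rfloor$ points farthest from $X$ in each large class $Y$, found by linear-time selection. Property 1 holds by construction. The running time follows from $|Q|\le rs$.

Let $X^{\mathrm{opt}}$ be optimal for $P$. For finite $q$ we have $\mathbb E\operatorname{cost}(Q,X^{\mathrm{opt}})^q=\mathrm{OPT}^q$, because distances to linear subspaces are homogeneous. By Markov's inequality,
$$\operatorname{cost}(Q,X^{\mathrm{opt}})\le(1+\eta)\mathrm{OPT}$$
with probability at least $\eta/2$. For $q=\infty$ this inequality always holds.

With probability at least $\eta/4$, this inequality holds and Lemma 12, with error $\delta/2$, holds for every large class. With probability at least $\eta/8$, the call to Lemma 11 also succeeds. Then $\operatorname{cost}(Q,X)\le(1+\eta)^3\mathrm{OPT}$.

Assume these events. In a large class, $\lfloor\delta|Y|\rfloor\ge\delta|Y|/2$. So for all $\tau\ge0$,
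$$\#\{p\in Y\setminus Z:\operatorname{dist}(p,X)>(1+\eta)\tau\}\le\frac{|Y|}{s}\,\#\{\text{unscaled samples $p$ from }Y:\operatorname{dist}(p,X)>\tau\}.$$
For finite $q$, integrate against $q\tau^{q-1}d\tau$ and add up all classes. For $q=\infty$, take $\tau=\operatorname{cost}(Q,X)$. In both cases $\operatorname{cost}(P\setminus Z,X)\le(1+\eta)\operatorname{cost}(Q,X)$. ∎

**Proof of Theorem 1.** Put
$$\eta=\varepsilon/16,\qquad r=3\gamma,\qquad R=\lceil(km+r)(1+1/\eta)\rceil .$$
Take $N$ from Corollary 10. All of these are constants. Put $\delta=1/(2N\lceil n^{1/r}\rceil)$. The algorithm has three steps.

1. For $t=1,\dots,N$, classify the points by the number of sets among $Z_1,\dots,Z_{t-1}$ that contain them. Run Lemma 13 on this partition $\lceil(8/\eta)\ln(6N)\rceil$ times. Keep the pair $(X_t,Z_t)$ with the smallest value of $\operatorname{cost}(P\setminus Z_t,X_t)$.
2. For each $J\subseteq[N]$ of size $R$, assign every point $p$ to an index $i$ that minimizes $\rho_{J,i}(p)$. Fit one $j$-space to each of the $k$ parts using (T1), with failure probability at most $1/(6k)$.
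3. Return the cheapest solution found in step 2.

*Every point lies in fewer than $r$ of the sets $Z_t$.* Consider any moment of step 1. Let $n_a$ be the number of points that lie in at least $a$ of the sets chosen so far. In every earlier round, the class with count $a$ had at most $n_a$ points, and at most a $\delta$ fraction of them moved to the next class. Hence $n_{a+1}\le N\delta n_a$, and
$$n_r\le(N\delta)^rn\le2^{-r}<1 .$$
In particular, there are never more than $r$ classes, as Lemma 13 requires.

*Running time.* We have $\delta^{-3\gamma}=\delta^{-r}=O(n)$. The algorithm therefore performs a constant number of computations, each taking time $O(nd)$. All constants are computable.

*Approximation.* With probability at least $5/6$,
$$\operatorname{cost}(P\setminus Z_t,X_t)\le(1+\eta)^4\mathrm{OPT}\quad\text{for all }t .$$
Assume this, and let $J$ be given by Corollary 10. By (6), each point $p$ has at least $R-km-r\ge R/(1+\eta)$ indices $t\in J$ such that $p\notin Z_t$ and $\operatorname{dist}(p,X_t)\ge\rho_J(p)$. For finite $q$ this gives
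$$\sum_{p\in P}\rho_J(p)^q\le\frac{1+\eta}{R}\sum_{t\in J}\operatorname{cost}(P\setminus Z_t,X_t)^q .$$
For $q=\infty$, one such index per point suffices. In both cases
$$\|(\rho_J(p))_{p\in P}\|_q\le(1+\eta)^5\mathrm{OPT}.$$

In the partition defined by this $J$, every point $p$ of part $i$ lies within distance $(1+\eta)\rho_J(p)$ of $F_i^*$. With probability at least $5/6$, all $k$ calls to (T1) for this partition succeed. They then give a solution of cost at most $(1+\eta)^7\mathrm{OPT}$. The overall success probability is at least $2/3$.

For affine flats, Lemma 4 costs one more factor $1+\eta$, and $(1+\eta)^8\le1+\varepsilon$. ∎

## 6. Proof of Theorem 2

By Lemma 4, it suffices to treat $j$-spaces. Say that $p$ is *near* a solution $X$ if $\operatorname{dist}(p,X)\le1+\eta$. Say that $p$ is *far* from $X$ if $\operatorname{dist}(p,X)>(1+\eta)^2$.

*Step 1: a shattering bound.* Call solutions $X_1,\dots,X_r$ *shattered* if, for every $I\subseteq[r]$, some point $p_I$ is far from $X_t$ for $t\in I$ and near $X_t$ for $t\notin I$. We show that this is impossible when $r$ is a large enough constant.

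Use (T2) with $\beta=1/(2r)$, so that $D=O(\log 2r)$. By averaging, some $\Gamma$ satisfies (1) for $p_I$ and all the $X_t$, for at least $2^{r-1}$ sets $I$. For each of these sets,
$$I=\{t:\operatorname{dist}(\Gamma p_I,\Gamma X_t)>(1+\eta)^2\}.$$
The right side is determined by the position of $(\Gamma p_I)(\Gamma p_I)^\top$ relative to $kr$ hyperplanes in $\mathbb R^{D^2}$. It therefore takes at most $(2kr)^{O(D^2)}=2^{O(\log^3 2r)}$ values. For large $r$ this is less than $2^{r-1}$.

Fix such an $r$. Put $R=km+r$ and take $N$ from Corollary 10. Choose $\delta\in(0,1)$ so small that
$$\binom Nr\,(2^rr\delta)^{2^{-r}}<1 .\tag{7}$$
Put $c^*=\lceil C\delta^{-3}\rceil$, where $C$ comes from Lemma 12 with $\beta=1/2$.

*Step 2: a random solution that is near each point.* Let $\mu$ be any distribution on $P$. Some sample of size $c^*$ satisfies the conclusion of Lemma 12. By hypothesis, some solution $X$ lies within distance $1$ of that sample. Taking $\tau=1$ shows that the points not near $X$ have $\mu$-mass at most $\delta$.

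There are only finitely many possible sets of near points. By the minimax theorem, there is a finitely supported distribution $\mathcal D$ on solutions such that
$$\Pr_{X\sim\mathcal D}[\,p\text{ is not near }X\,]\le\delta\quad\text{for every }p\in P .$$

*Step 3: independent solutions rarely share a far point.* A *witness* for an $r$-tuple of solutions is a point of $P$ that is far from all of them. Fix one witness for each tuple that has one. Let $\theta$ be the probability that $r$ independent samples from $\mathcal D$ have a witness.

Draw $2r$ independent solutions $X_t^0,X_t^1$, $t\in[r]$. Apply Cauchy–Schwarz once in each coordinate. This shows that, with probability at least $\theta^{2^r}$, all $2^r$ tuples $(X_1^{\omega_1},\dots,X_r^{\omega_r})$ with $\omega\in\{0,1\}^r$ have witnesses.

The witness of a tuple is independent of the $r$ solutions outside that tuple. So the probability that some witness fails to be near some solution outside its tuple is at most $2^rr\delta$. If all witnesses exist and no such failure occurs, then $X_1^1,\dots,X_r^1$ are shattered. By Step 1, we must have $\theta^{2^r}\le2^rr\delta$.

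*Step 4: consensus.* Draw $N$ independent solutions from $\mathcal D$. By Step 3, (7) and the union bound, there is an outcome $X_1,\dots,X_N$ in which every point of $P$ is far from fewer than $r$ of them.

Take $J$ and $X^*=(F_1^*,\dots,F_k^*)$ from Corollary 10. Since $|J|=km+r$, (6) shows that each $p\in P$ has an index $t\in J$ with
$$\rho_J(p)\le\operatorname{dist}(p,X_t)\le(1+\eta)^2 .$$
Hence $\operatorname{dist}(p,X^*)\le(1+\eta)^3$ for all $p\in P$. Lemma 4 costs one more factor $1+\eta$, so choosing $\eta$ with $(1+\eta)^4\le1+\varepsilon$ completes the proof. ∎

## References

1. P. K. Agarwal, C. M. Procopiuc, K. R. Varadarajan. Approximation algorithms for a $k$-line center. *Algorithmica* 42, 2005.
2. R. I. Arriaga, S. Vempala. An algorithmic theory of learning: robust concepts and random projection. FOCS 1999.
3. M. Bentert, F. V. Fomin, P. A. Golovach, S. Saha, S. Seetharaman, K. Simonov, A. Upasana. Line cover and related problems. STACS 2026; arXiv:2512.17268.
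4. A. Brown, A. Laddha, M. Singh. Maximizing the minimum eigenvalue in constant dimension. arXiv preprint, January 2024.
5. B. Bukh, P.-S. Loh, G. Nivasch. Classifying unavoidable Tverberg partitions. *J. Comput. Geom.* 8, 2017.
6. K. L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *J. ACM* 42, 1995.
7. A. Deshpande, L. Rademacher, S. Vempala, G. Wang. Matrix approximation and projective clustering via volume sampling. *Theory of Computing* 2, 2006.
8. H. Ding, J. Xu. Linear time algorithm for projective clustering. arXiv:1204.6717.
9. M. Edwards, K. Varadarajan. No coreset, no cry: II. FSTTCS 2005.
10. D. Feldman, M. Langberg. A unified framework for approximating and clustering data. STOC 2011.
11. D. Feldman, M. Schmidt, C. Sohler. Turning big data into tiny data. *SIAM J. Comput.* 49, 2020.
12. S. Har-Peled. No coreset, no cry. FSTTCS 2004.
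13. S. Har-Peled, K. R. Varadarajan. Projective clustering in high dimensions using core-sets. SoCG 2002.
14. S. Har-Peled, K. R. Varadarajan. High-dimensional shape fitting in linear time. *Discrete Comput. Geom.* 32, 2004.
15. A. Kumar, Y. Sabharwal, S. Sen. Linear-time approximation schemes for clustering problems in any dimensions. *J. ACM* 57, 2010.
16. Y. Li, P. M. Long, A. Srinivasan. Improved bounds on the sample complexity of learning. *J. Comput. Syst. Sci.* 62, 2001.
17. V. Madan, M. Singh, U. Tantipongpipat, W. Xie. Combinatorial algorithms for optimal design. COLT 2019.
18. N. Megiddo, A. Tamir. On the complexity of locating linear facilities in the plane. *Oper. Res. Lett.* 1, 1982.
19. A. Pór. Universality of vector sequences and universality of Tverberg partitions. arXiv preprint, 2018.
20. N. D. Shyamalkumar, K. Varadarajan. Efficient subspace approximation algorithms. *Discrete Comput. Geom.* 47, 2012.
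21. M. Tukan, X. Wu, S. Zhou, V. Braverman, D. Feldman. New coresets for projective clustering and applications. AISTATS 2022; arXiv:2203.04370.
22. K. Varadarajan, X. Xiao. A near-linear algorithm for projective clustering integer points. SODA 2012.
23. D. P. Woodruff. Sketching as a tool for numerical linear algebra. *Found. Trends Theor. Comput. Sci.* 10, 2014.
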